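\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dbar}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\mathfrak S}
\newcommand{\bS}{\mathbf S}
\newcommand{\bF}{\mathbf F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\title{Finite-time blow-up of Gaussian initial data for the focusing Davey--Stewartson II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a blow-up criterion for the focusing Davey--Stewartson II equation with Schwartz initial data having a reflection symmetry. The criterion is that the winding number of a Fredholm determinant is not zero. For nonnegative radial data we compute this number by following the determinant through the Faddeev exceptional points. In particular, the solution with initial value $ae^{-|z|^2}$ blows up in finite time for all $a\in[1.5,2.3]$, and for all large $a$ outside a discrete set. The blow-up persists under small symmetric perturbations. Its profile and rate are also studied.
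\end{abstract}

\section{Introduction}

We consider the focusing Davey--Stewartson II equation
\begin{equation}\label{ds}
iq_t+q_{xy}+\phi q=0,\quad \Delta\phi=8(|q|^2)_{xy},\quad q|_{t=0}=q_0,\quad z=x+iy\in\C,
\end{equation}
where $\phi(\cdot,t)\in L^2$ and
\begin{equation}\label{schw}
\mbox{$q_0$ belongs to the complex Schwartz space $\cS=\cS(\R^2)$.}
\end{equation}
A rotation by $\pi/4$ gives the more familiar form with $\partial_x^2-\partial_y^2$. The mass $\|q\|_2^2$ is conserved. The lump $(1+|z|^2)^{-1}$ is a stationary solution of mass $\pi$; see \cite{APP}.

For each $q_0\in L^2$, equation (\ref{ds}) has a unique maximal solution in the class $C([0,t_*);L^2)\cap L^4_{loc}([0,t_*);L^4)$; see \cite{GS}. We say that it blows up if $t_*<\infty$. We are concerned with two problems.

\begin{problem}\label{p1}
Decide whether blow-up occurs under assumption (\ref{schw}). Find a criterion that applies to prescribed data, for example to Gaussians.
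\end{problem}

\begin{problem}\label{p2}
Find the profile and the rate of this blow-up.
\end{problem}

Solutions are global for small data \cite{GS}, \cite{Sung}, and for all $L^2$ data in the defocusing case \cite{NRT}. For (\ref{ds}) the virial argument gives nothing, since the dispersion is indefinite. The blow-up solutions in the literature known to us are explicit and have algebraically decaying data. They are the pseudoconformal image of the lump, found by Ozawa \cite{Oz}, and the solutions obtained by Taimanov \cite{T2} with the Moutard transformation. Lakshtanov and Vainberg \cite{LV1}, \cite{LV2} solved (\ref{ds}) for a dense set of large data away from a possible singular set, without deciding whether this set is empty.

Blow-up for large Gaussians and for perturbed lumps has been observed numerically; see \cite{BMS}, \cite{KMR}, \cite{KS}. In connection with problem \ref{p2}, Klein and Stoilov \cite{KS} conjectured that the profile is the lump and that its width is proportional to $t_*-t$.

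Our approach comes from the paper of Lakshtanov, Novikov and Vainberg \cite{LNV} on the Schr\"odinger equation at fixed energy. There the singularities of the nonlinear evolution are viewed as zeros of the Fredholm determinant of the inverse problem, and this determinant is studied along a family of potentials $sv$. Exceptional points are passed by comparing the Faddeev Green function with a fixed Green function. The difference is a contour integral of exponentials, which leads to an integral equation on the contour. In \cite{LNV} these ideas show that the determinant is almost everywhere different from zero. We use them to show that it must have zeros.

We call $q$ \emph{symmetric} if
\begin{equation}\label{sym}
q(\bar z)=\overline{q(z)}.
\end{equation}
Real radial functions are symmetric. For symmetric potentials the determinant has a complex square root on the real axis. If this square root winds around the origin, the solution blows up; see theorem \ref{crit} in section \ref{s3}. For radial data we compute the winding number from the equation on the contour; see theorem \ref{radial} in section \ref{s4}.

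As a result we solve problem \ref{p1}. In particular, \emph{the solution with $q_0=ae^{-|z|^2}$ blows up in both time directions for every $a\in[1.5,2.3]$, and for every sufficiently large $a$ outside a discrete set}; see theorem \ref{gauss} in section \ref{s5}. The same theorem gives blow-up for smooth compactly supported data.

In addition, for mass below $2\pi$ we show that $|q|$ has the lump profile, and that the width predicted in \cite{KS} is attained for generic even data satisfying our criterion; see theorem \ref{prof}. Remark \ref{open} lists what is not proved. All proofs are given in sections \ref{s6}--\ref{s9}.

\section{Preliminary results of direct and inverse scattering}

\subsection{Faddeev functions and exceptional points}

Let $\partial=\partial_z$, $\dbar=\partial_{\bar z}$, $\langle z\rangle=(1+|z|^2)^{1/2}$, and
\[
e_k(z)=e^{kz-\bar k\bar z},\quad Pf(z)=\frac1\pi\int\frac{f(w)}{z-w},\quad \bar Pf=\overline{P\bar f},\quad (\Theta_tf)(z)=e^{t(z^2-\bar z^2)}f(z).
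\]
Integrals with no indicated measure are area integrals over $\C$. Let $\cH$ be the Hilbert space with norm $\|\langle z\rangle^{-3}f\|_2$, and let $\|q\|_*=\sup\langle z\rangle^5|q|$.

We use the Schatten classes $\Sp_p$ and the determinants $\det_p$, $p=2,3$; see \cite[chapter 9]{Si}. In terms of the eigenvalues $\lambda$ of $X\in\Sp_p$,
\[
{\det}_2(I+X)=\prod(1+\lambda)e^{-\lambda},\qquad {\det}_3(I+X)=\prod(1+\lambda)e^{-\lambda+\lambda^2/2}.
\]
These functions of $X$ are analytic, are Lipschitz on bounded sets, and vanish exactly when $I+X$ is not invertible. Otherwise their logarithmic derivative is $\tr[(-X)^{p-1}(I+X)^{-1}\dot X]$.

For $q\in\cS$ and $k\in\C$ we define, on $\cH$,
\begin{equation}
C_k=Pe_{-k}q,\quad \bar C_k=\bar Pe_k\bar q,\quad T_k=C_k\bar C_k,\quad D(k)={\det}_2(I+T_k).
\end{equation}
When necessary, the potential is shown in square brackets. The zeros of $D$ are the \emph{exceptional points}. Let $\cR$ be the set of all $q\in\cS$ without exceptional points.

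If $k$ is not exceptional, the system
\begin{equation}\label{mu}
\mu_1=1-C_k\bar\mu_2,\qquad \mu_2=C_k\bar\mu_1
\end{equation}
has a unique solution, and $\mu_1=(I+T_k)^{-1}1$. The Faddeev functions $m_1=\mu_1$, $m_2=e_{-k}\bar\mu_2$ satisfy
\begin{equation}\label{dirac}
\dbar m_1=-qm_2,\qquad (\partial+k)m_2=\bar qm_1.
\end{equation}
The scattering transform $\bS$ and its linearization $\bF$ are defined by
\begin{equation}
\bS q(k)=\ell_k(m_1),\quad \bF q(k)=\ell_k(1),\quad\mbox{where }\ \ell_k(f)=\frac1\pi\int e_k\bar qf.
\end{equation}
Note that $\|\bF q\|_2=\|q\|_2$. Changes of variables show that $\bS$ preserves evenness and property (\ref{sym}), and that $D$ is even if $q$ is even and radial if $q$ is radial.

\begin{lemma}\label{basic}
Let $q\in\cS$. Then:
\begin{enumerate}
\item for $p>2$, $\|C_k\|_{\Sp_p}\le c_p\|q\|_*$, and $C_k[\Theta_tq]\in\Sp_p$ is smooth in $(k,t)$;
\item $\|T_k[\Theta_tq]\|_{\Sp_2}\to0$ as $|k|+|t|\to\infty$;
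\item $\cR$ is open with respect to $\|\cdot\|_*$, and $\bS:\cR\to\cS$ is continuous in the topology of $\cS$; for $q\in\cR$ we have $m_1\to1$ and $km_2\to\bar q$ as $k\to\infty$, uniformly in $z$;
\item outside the exceptional points, with $b=\bS q$,
\begin{equation}\label{dbar}
\dbar_km_1=-e_{-k}b\,\bar m_2,\qquad \dbar_km_2=e_{-k}b\,\bar m_1.
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{The Fredholm determinant and the time evolution}

\begin{lemma}\label{det}
Let $q\in\cS$. Then $D$ is smooth and nonnegative, and has finitely many zeros $k_j$. Near each of them $D=c_j|k-k_j|^{2n_j}+O(|k-k_j|^{2n_j+1})$, where $c_j>0$ and $n_j$ is a positive integer. In addition,
\begin{gather}
\partial_k\dbar_k\ln D=|\bS q|^2-|\bF q|^2+\pi\sum n_j\delta_{k_j},\label{lap}\\
\|q\|_2^2=\|\bS q\|_2^2+\pi\sum n_j.\label{mass}
\end{gather}
\end{lemma}

\begin{proposition}\label{evol}
The map $\bS$ is an involution of $\cR$. Let $q_0\in\cR$, $b=\bS q_0$, and $D_t=D[\Theta_tb]$. Then the maximal time $t_*$ for (\ref{ds}) is the first positive time at which $D_t$ has a zero, or $\infty$ if there is none. In addition,
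\begin{equation}
q(\cdot,t)=\bS\Theta_tb\in\cS,\qquad 0\le t<t_*.
\end{equation}
If $t_*<\infty$ and $z_j$ are the zeros of $D_{t_*}$, of orders $2n_j$, then
\begin{equation}\label{conc}
|q(\cdot,t)|^2\rightharpoonup|\bS\Theta_{t_*}b|^2+\pi\sum n_j\delta_{z_j}\quad\mbox{as }t\uparrow t_*.
\end{equation}
The analogous statements hold for negative times.
\end{proposition}

The statements of this section are auxiliary. Equation (\ref{dbar}) and the construction of solutions from it go back to \cite{FA}, \cite{BC}, \cite{Sung}. A regularized determinant for this problem and its $\dbar$-derivative were used by Perry \cite{Pe}. The integer term in (\ref{mass}) is an analogue of the quaternionic Pl\"ucker formula \cite{FLPP}. Since we need these facts for large potentials, we prove them in section \ref{s6}.

\section{The index and the blow-up criterion}\label{s3}

Let $Rf(z)=f(\bar z)$. For symmetric $q\in\cS$ and real $k$ we put
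\begin{equation}
K_k=C_kR,\qquad \tau(k)={\det}_3(I-iK_k).
\end{equation}

\begin{lemma}\label{tau}
We have $|\tau|^2=D$ on $\R$, and $\tau[\Theta_tq](k)\to1$ as $|k|+|t|\to\infty$. Where $\tau\neq0$,
\begin{equation}\label{arg}
\frac{d}{dk}\arg\tau=\bF q-\bS q.
\end{equation}
\end{lemma}

If $q$ has no real exceptional points, we define its \emph{index} $\nu(q)\in\mathbb Z$ as the winding number of $\tau(k)$, $k\in\R$. It is locally constant with respect to $\|\cdot\|_*$. Integration of (\ref{arg}) and Fourier inversion give
\begin{equation}\label{index}
2\pi\nu(q)=\int_\R q(x)\,dx-\int_\R\bS q(k)\,dk,\qquad q\in\cR.
\end{equation}
Both integrals are taken over the real axis.

\begin{theorem}\label{crit}
Let $q_0\in\cR$ be symmetric and let $\nu(q_0)\ne0$. Then the solution of (\ref{ds}) blows up at a finite positive time and at a finite negative time, with the concentration of mass (\ref{conc}). The same is true for every symmetric $q_0'\in\cS$ with sufficiently small $\|q_0'-q_0\|_*$.
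\end{theorem}

The proofs of lemma \ref{tau} and theorem \ref{crit} are in section \ref{s7}.

\section{Passing through the exceptional points}\label{s4}

In this section $q=q(r)\ge0$ is radial, $r=|z|$. For $n=0,1,\dots$ we consider the Hilbert--Schmidt operators on $L^2(0,\infty)$
\begin{equation}\label{Gn}
(G_n\varphi)(r)=2\sqrt{q(r)}\int_0^r\Big(\frac\rho r\Big)^{n+1/2}\sqrt{q(\rho)}\,\varphi(\rho)\,d\rho.
\end{equation}
Let $\beta_{1,n}\ge\beta_{2,n}\ge\dots$ be the singular values of $G_n$, and let $N_n$ be the number of those greater than $1$. Note that $\|G_n\|\to0$ as $n\to\infty$. These operators encode the reduction of a radial Dirac operator to the Zakharov--Shabat system; cf.\ \cite{T1}.

We also consider the compact self-adjoint operator $B=iq^{1/2}PRq^{1/2}$ on $L^2(\C)$. For compactly supported $q$ and real $s$ with $I-sB$ invertible, we define the generalized scattering data
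\begin{equation}
h_n(s)=\frac s\pi\big\langle(I-sB)^{-1}v_n,v_n\big\rangle,\qquad v_n=q^{1/2}z^n.
\end{equation}

\begin{lemma}\label{contour}
Let $q\in C_0^\infty$ be radial and nonnegative, let $s\geq0$, and let $I-sB$ be invertible. Then, for real $k$,
\begin{equation}\label{glob}
\tau[sq](k)=\tau[sq](0)\,e^{\gamma(k,s)}\det\big(I-iM(k,s)\big).
\end{equation}
Here $\gamma$ is continuous for all $k$ and $s$, and $M$ is the self-adjoint trace class operator on $L^2(0,1)$ with kernel
\begin{equation}\label{M}
M(k,s;\varsigma,\varsigma')=\sum_{n\ge0}(-1)^n\frac{k^{2n+1}}{(n!)^2}\,h_n(s)\,(\varsigma\varsigma')^n.
\end{equation}
\end{lemma}

Lemma \ref{contour} is our counterpart of lemmas 3.1 and 6.1 of \cite{LNV}. The contour is the segment $[0,k]$, and the fixed Green function is the one at $k=0$. The exceptional values of $s$ appear in (\ref{glob}) as poles of the functions $h_n$, and this allows us to count their contributions.

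\begin{theorem}\label{radial}
Let $q\in\cS$ be radial and nonnegative. Then $q\in\cR$ if and only if $\beta_{j,n}\ne1$ for all $j,n$. In this case
\begin{equation}\label{alt}
\nu(q)=N_0-N_1+N_2-N_3+\dots
\end{equation}
\end{theorem}

Both statements are proved in section \ref{s8}.

\section{Applications to Gaussian and other radial data}\label{s5}

Let $f\in\cS$, $f\not\equiv0$, be radial, nonnegative and nonincreasing in $r$. Put $a_{j,n}=1/\beta_{j,n}[f]$, and let $\mathcal A$ be the set of these numbers. Each bounded interval contains finitely many points of $\mathcal A$.

\begin{theorem}\label{gauss}
In each of the following cases $q_0=af$ satisfies the assumptions of theorem \ref{crit}, so that the solution blows up in both time directions.
\begin{enumerate}
\item $a\notin\mathcal A$ and $a_{j,n}<a<a_{j,n+1}$ for some $j$ and some even $n$. All these intervals are nonempty.
\item $a\notin\mathcal A$ is sufficiently large, the function $F(r)=rf(r)$ attains its maximum at a single point $r_0$, and
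\[
\omega=r_0\big(-F''(r_0)/F(r_0)\big)^{1/2}\notin\mathbb Z.
\]
For $f=e^{-r^2}$ these conditions on $F$ hold, with $\omega=\sqrt2$.
\item $f=e^{-r^2}$ and $1.5\le a\le2.3$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{prof}
Let $q_0$ satisfy the assumptions of theorem \ref{crit}, and let $\|q_0\|_2^2<2\pi$. Then (\ref{conc}) contains a single atom, of mass $\pi$. There are $z(t)\in\C$, $L(t)>0$ and $\kappa\in[0,\infty)$ such that, as $t\uparrow t_*$,
\begin{gather}
L(t)\,|q(z(t)+L(t)w,t)|\to\frac1{1+|w|^2}\quad\mbox{locally uniformly in }w,\label{lump}\\
L(t)\|q(\cdot,t)\|_\infty\to1,\qquad \frac{L(t)}{t_*-t}\to\kappa.\label{rate}
\end{gather}
If $q_0(-z)=q_0(z)$, then $z(t)=0$. Among the even data satisfying the above assumptions, $\kappa>0$ on an open dense set in the topology of $\cS$.
\end{theorem}

Theorem \ref{prof} applies to $ae^{-|z|^2}$ with $1.5\le a<2$. These solutions therefore blow up at the origin, with the lump profile, and $\|q(\cdot,t)\|_\infty\ge c/(t_*-t)$ near $t_*$.

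\begin{remark}\label{open}
We make no assertion for $a\in\mathcal A$ or when the index is zero. Also, $\kappa>0$ is proved for generic small even symmetric perturbations of these Gaussians, not for the Gaussians themselves. Thus problem \ref{p2} is solved only in part.
\end{remark}

Section \ref{s9} contains the proofs of theorems \ref{gauss} and \ref{prof}.

\section{Proofs of lemmas \ref{basic}, \ref{det} and proposition \ref{evol}}\label{s6}

\subsection{Proof of lemma \ref{basic}}

The operator $P$ is a Fourier multiplier of modulus $2/|\xi|$. Its part with $|\xi|<1$ has a bounded kernel. To the rest we apply the inequality $\|u(x)v(-i\nabla)\|_{\Sp_p}\le c\|u\|_p\|v\|_p$, $2\le p<\infty$; see \cite[theorem 4.1]{Si}. This gives $\langle z\rangle^{-2}P\langle z\rangle^{-2}\in\Sp_p(L^2)$ for $p>2$, and item 1 follows.

The kernel of $T_k[\Theta_tq]$ has modulus $|J(z,w)q(w)|$, where
\[
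J(z,w)=\frac1{\pi^2}\int\frac{e_{-k}(\zeta)e^{t(\zeta^2-\bar\zeta^2)}q(\zeta)}{(z-\zeta)(\bar\zeta-\bar w)},\qquad |J|\le c\Big(1+\ln^+\frac1{|z-w|}\Big).
\]
For $h\in\cS$ we have $\int e_{-k}\Theta_th\to0$ as $|k|+|t|\to\infty$. For bounded $t$ this follows by integration by parts, and for large $t$ from the dispersive bound $c/|t|$, which is uniform in $k$. By density the same holds for $h\in L^1$. Hence $J\to0$ for $z\neq w$, and dominated convergence gives item 2.

By items 1 and 2, for $q\in\cR$ the operators $(I+T_k)^{-1}$ are bounded uniformly in $k$, and this persists under perturbations small in $\|\cdot\|_*$. Let $\Gamma_k$ be the convolution with $e_{-k}(z)/(\pi\bar z)$. Then
\begin{equation}\label{sys}
T_k=Pq\Gamma_k\bar q,\qquad m_1=1-P(qm_2),\qquad m_2=\Gamma_k(\bar qm_1).
\end{equation}
Let $\cH^j$ consist of the functions whose derivatives up to order $j$ lie in $\cH$. The kernel of a $k$-derivative of $\Gamma_k$ of order $l$ is bounded by $c|z|^{l-1}$, and $\nabla P$ is bounded on $L^2$. Therefore $T_k$ and its $k$-derivatives map $\cH^j$ to $\cH^{j+1}$, uniformly in $k$. Consequently $(I+T_k)^{-1}$ and its $k$-derivatives are uniformly bounded on each $\cH^j$.

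Thus $\bar qm_1$ and its $k$-derivatives are bounded in $\cS$, uniformly in $k$, and $\bS q\in\cS$. The bounds are uniform along convergent sequences in $\cR$. Together with pointwise convergence in $k$, this gives the continuity of $\bS$. The limits in item 3 follow from (\ref{sys}) and the identity $k\Gamma_kh=h-\Gamma_k\partial h$.

Finally,
\begin{equation}\label{rank}
(\dbar_k\Gamma_k)h=\frac{e_{-k}}\pi\int e_kh.
\end{equation}
Hence $y=\dbar_km$ solves $y_1=-P(qy_2)$, $y_2=be_{-k}+\Gamma_k(\bar qy_1)$. By the complex conjugate of (\ref{sys}), the pair $be_{-k}(-\bar m_2,\bar m_1)$ solves the same system. Uniqueness gives (\ref{dbar}). \qed

\subsection{Proof of lemma \ref{det}}

By lemma \ref{basic}, $D$ is smooth and $D\to1$ at infinity. It is real, since $C_k\bar C_k$ and its complex conjugate $\bar C_kC_k$ have the same nonzero eigenvalues.

Let $D(k)\neq0$. By (\ref{rank}), $(\dbar_kT_k)f=\ell_k(f)\,C_k1$. By (\ref{mu}), $(I+T_k)^{-1}C_k1=\mu_2$. Therefore
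\[
\dbar_k\ln|D|=\ell_k(\mu_2-C_k1)=\frac1\pi\int\bar q\,\bar m_2-\frac1\pi\int\bar q\,\overline{\Gamma_k\bar q}.
\]
Applying $\partial_k$ and using (\ref{dbar}), (\ref{rank}), we obtain
\begin{equation}\label{lap0}
\partial_k\dbar_k\ln|D|=|\bS q|^2-|\bF q|^2\quad\mbox{where }D\ne0.
\end{equation}
Choose a smooth real $u_0$ with $\partial\dbar u_0=|\bF q|^2$. The function $\ln|D|+u_0$ is upper semicontinuous, and it is subharmonic on the open set where it is finite. Hence it is subharmonic on $\C$.

Let $D(k_j)=0$. The mean of this function over the circle $|k-k_j|=r$ is convex in $\ln r$, so it is at least $c\ln r$ for small $r$. Thus $D$ vanishes at $k_j$ to a finite order $p$. Let $Q$ be the leading homogeneous Taylor polynomial, and write $\ln|Q|=p\ln r+\varphi(\theta)$. Rescaling (\ref{lap0}) gives $\Delta\ln|Q|\ge0$, that is $\varphi''\ge0$, wherever $Q\ne0$. The set where $\varphi$ attains its maximum is then both open and closed, so $\varphi$ is constant. Hence $p=2n_j$ is even and $Q=c_j|k-k_j|^{2n_j}$.

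It follows that the zeros are isolated and finite in number, and that $D>0$ elsewhere. The flux of $\nabla\ln D$ through a small circle around $k_j$ tends to $4\pi n_j$, which gives (\ref{lap}). To get (\ref{mass}), test (\ref{lap}) against a cutoff $\chi(k/\rho)$ and let $\rho\to\infty$. The left side tends to zero because $\ln D\to0$ at infinity. \qed

\subsection{Proof of proposition \ref{evol}}

Let $q\in\cR$ and $b=\bS q$. Note that $e_k(z)=e_z(k)$. By lemma \ref{basic} and Liouville's theorem, $m(z,\cdot)$ solves (\ref{mu}) with potential $b$, variable $k$ and parameter $z$. If $z$ is not exceptional for $b$, it follows that $\overline{\bS b(z)}=\lim km_2=\overline{q(z)}$. Now (\ref{mass}), applied to $q$ and to $b$, gives $\|q\|_2=\|b\|_2$ and shows that $b$ has no exceptional points. Thus $\bS$ is an involution of $\cR$.

Let $b=\bS q_0$, and let $t_1$ be the first positive time with $\Theta_{t_1}b\notin\cR$. For $0\le t<t_1$ put $q=\bS\Theta_tb$; this is a continuous curve in $\cS$. The Faddeev function $m(z,k,t)$ of $q$ solves (\ref{mu}) with potential $\Theta_tb$. So it is smooth in $(z,t)$, and it has expansions at $k=\infty$ that can be differentiated in $z$ and $t$. By (\ref{dirac}) and (\ref{sys}),
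\[
m_1=1+\frac\alpha k+O(k^{-2}),\quad m_2=\frac{\bar q}k+\frac{\alpha\bar q-\partial\bar q}{k^2}+O(k^{-3}),\quad \alpha=-P|q|^2.
\]
Put $g=-\partial\alpha$ and $\psi=e^{kz-tk^2}m$. Then $\dbar_k\psi_1=-b\bar\psi_2$ and $\dbar_k\psi_2=b\bar\psi_1$. The coefficients do not depend on $(z,t)$, and the operator $\mathcal L=\partial_t+\partial^2+\dbar^2$ is real. Hence the pair
\[
Y_1=\mathcal L\psi_1+2g\psi_1+2(\dbar q)\psi_2,\qquad Y_2=\mathcal L\psi_2+2\bar g\psi_2-2(\partial\bar q)\psi_1
\]
solves the same system. By the expansions, $e^{-kz+tk^2}Y\to0$ as $k\to\infty$. Since $\Theta_tb\in\cR$, we conclude that $Y=0$. The coefficient of $1/k$ in $e^{-kz+tk^2}Y_2$ gives
\[
\bar q_t+(\dbar^2-\partial^2)\bar q+2(\bar g-g)\bar q=0.
\]
This is (\ref{ds}) with $\phi=-4\operatorname{Im}g$. By uniqueness, $q$ is the solution of the Cauchy problem on $[0,t_1)$.

Let $t_1<\infty$. As $t\uparrow t_1$, we have $q\to\bS\Theta_{t_1}b$ locally uniformly outside the points $z_j$. By (\ref{lap}),
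\begin{equation}\label{dens}
|q|^2=\partial\dbar\ln D_t+|\bF\Theta_tb|^2,\qquad t<t_1.
\end{equation}
The flux of $\nabla\ln D_t$ through a fixed small circle around $z_j$ converges to that of $\nabla\ln D_{t_1}$. Using (\ref{lap}) at $t_1$, we obtain (\ref{conc}) with $t_1$ in place of $t_*$. In particular, $q$ has no limit in $L^2$, so $t_*=t_1$. \qed

\section{Proofs of lemma \ref{tau} and theorem \ref{crit}}\label{s7}

\subsection{Proof of lemma \ref{tau}}

Write $K=K_k$ and $f^\sharp=\overline{Rf}$. By (\ref{sym}), $RC_kR=\bar C_k$, so $K^2=T_k$. Also $K$ commutes with $\sharp$. Hence its eigenvalues $\lambda$ are symmetric with respect to $\R$, and
\[
\bar\tau={\det}_3(I+iK),\qquad |\tau|^2=\prod(1+\lambda^2)e^{-\lambda^2}=D.
\]
By Weyl's inequality, $\sum|\lambda|^3\le\|T_k\|^{1/4}\|K\|_{\Sp_{5/2}}^{5/2}$. Thus the limit $\tau\to1$ follows from items 1 and 2 of lemma \ref{basic}.

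Since $\bar zR=Rz$ and $P(zh)=zPh-\pi^{-1}\int h$, the derivative of $K$ along the real axis is
\begin{equation}\label{Kdot}
\dot Kf=(Kz-zK)f+\ell_k(f)\,1.
\end{equation}
The operators $Kz$ and $zK$ belong to $\Sp_3(\cH)$, by the proof of item 1 of lemma \ref{basic}, and $(Kz)K=K(zK)$. By cyclicity of the trace, the commutator does not contribute to $\dot\tau/\tau=i\tr[K^2(I-iK)^{-1}\dot K]$. Further, $K^2(I-iK)^{-1}1=(I+iK)(1-m_1)$. Therefore
\[
\dot\tau/\tau=i\ell_k(1-m_1)-\ell_k\big(K(1-m_1)\big).
\]
The functions $1-m_1$ and $K(1-m_1)$ are invariant under $\sharp$, and $\ell_k$ is real on such functions. Taking imaginary parts gives (\ref{arg}). \qed

\subsection{Proof of theorem \ref{crit}}

The function $b=\bS q_0$ is symmetric, lies in $\cR$, and satisfies $\bS b=q_0$. So (\ref{index}) gives $\nu(b)=-\nu(q_0)\ne0$.

The potentials $\Theta_tb$ are symmetric. Suppose that $\tau[\Theta_tb](x)\ne0$ for all $x\in\R$ and $t\ge0$. By lemma \ref{tau}, this function of $(x,t)$ is then a homotopy in $\C\setminus0$ from the loop $\tau[b]$ to the constant loop $1$. This contradicts $\nu(b)\neq0$.

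Thus $D_t$ has a zero for some $t>0$, and proposition \ref{evol} gives the blow-up. Negative times are treated in the same way. The last assertion holds because $\cR$ is open and $\nu$ is locally constant. \qed

\section{Proofs of lemma \ref{contour} and theorem \ref{radial}}\label{s8}

\subsection{Separation of variables}\label{sep}

Let $E_n\subset L^2(\C)$ be the sum of the angular modes $e^{in\theta}$ and $e^{-i(n+1)\theta}$, $n\ge0$. The polar form of $\dbar$ gives
\[
B\big(r^{-1/2}\varphi\,e^{in\theta}\big)=i\,r^{-1/2}(G_n\varphi)\,e^{-i(n+1)\theta}.
\]
In general $B$ sends the mode $l$ to the mode $-l-1$, and $B=B^*$. Hence each $E_n$ is invariant, and the nonzero eigenvalues of $B$ on $E_n$ are $\pm\beta_{j,n}$. Note that $v_n\in E_n$.

Let $G_n\varphi=\beta\chi$ and $G_n^*\chi=\beta\varphi$, where $\beta>0$, $\varphi\neq0$. Put $\eta=n+1/2$ and
\[
\psi_1=\frac2\beta\int_r^\infty\Big(\frac r\rho\Big)^\eta\sqrt q\,\chi\,d\rho,\qquad \psi_2=\frac2\beta\int_0^r\Big(\frac\rho r\Big)^\eta\sqrt q\,\varphi\,d\rho.
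\]
Then $(\varphi,\chi)=\sqrt q\,(\psi_1,\psi_2)$. In the variable $y=\ln r$, the functions $\psi_1,\psi_2$ lie in $H^1(\R)$ and solve the Zakharov--Shabat system
\begin{equation}\label{zs}
\psi_1'=\eta\psi_1-\beta^{-1}2rq\,\psi_2,\qquad \psi_2'=\beta^{-1}2rq\,\psi_1-\eta\psi_2.
\end{equation}
The Wronskian of two such solutions is constant, hence zero. So the positive singular values of $G_n$ are simple.

If $q$ has compact support, then for large $r$ we have $\psi_1=0$ and $\psi_2=2\beta^{-1}r^{-\eta}\int_0^\infty\rho^\eta\sqrt q\,\varphi\,d\rho$. The last integral is not zero, since $\psi\not\equiv0$. This means that the eigenfunction of $B$ in $E_n$ with eigenvalue $\beta$ is not orthogonal to $v_n$.

\subsection{Proof of lemma \ref{contour}}

For real $k$ we have $iK_k=(iPe^{-kz}q^{1/2}R)(e^{kz}q^{1/2})$, a product of bounded operators between $\cH$ and $L^2$. Interchanging the factors preserves the nonzero eigenvalues and their multiplicities. So $\tau[sq](k)={\det}_3(I-sB_k)$, where $B_k$ acts on $L^2$ with kernel
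\[
\frac i\pi\,q^{1/2}(z)\,\frac{e^{k(z-\bar w)}}{z-\bar w}\,q^{1/2}(w),\qquad B_0=B.
\]
We compare the Faddeev Green function with the one at $k=0$:
\[
\frac{e^{k(z-\bar w)}}{z-\bar w}-\frac1{z-\bar w}=k\int_0^1e^{k\varsigma z}e^{-k\varsigma\bar w}\,d\varsigma.
\]
Thus $B_k-B=\frac{ik}\pi W_kW_{-k}^*$, where $W_k:L^2(0,1)\to L^2(\C)$ is the Hilbert--Schmidt operator
\[
W_k\varphi=\int_0^1q^{1/2}e^{k\varsigma z}\varphi(\varsigma)\,d\varsigma=\sum_n\frac{k^n}{n!}\langle\varphi,\varsigma^n\rangle v_n.
\]
For $X\in\Sp_3$ with $I+X$ invertible and $Y\in\Sp_1$,
\[
{\det}_3(I+X+Y)={\det}_3(I+X)\det\big(I+(I+X)^{-1}Y\big)\,e^{\tr(-Y+XY+Y^2/2)}.
\]
Indeed, this is immediate for $X$ of finite rank and extends by continuity. We take $X=-sB$ and $Y=-s(B_k-B)$. This gives (\ref{glob}) with
\[
M=\frac{ks}\pi W_{-k}^*(I-sB)^{-1}W_k.
\]
The vectors $v_n$ lie in mutually orthogonal invariant subspaces of $B$, so $M$ has the kernel (\ref{M}). The series converges in $\Sp_1$ because $\|v_n\|\le c^{n+1}$. \qed

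\subsection{Proof of theorem \ref{radial}}

The function $D$ is radial and has finitely many zeros, so only $k=0$ can be exceptional. The factorization of $K_0$ used above is valid for $q\in\cS$, and gives $\tau(0)={\det}_3(I-B)$. The first assertion now follows from subsection \ref{sep}.

Let $q\in\cR$. If $q$ is multiplied by the square of a radial cutoff with a large radius, then neither $\nu$ nor the numbers $N_n$ change. So we may assume that $q\in C_0^\infty$.

The function $\nu(sq)$, $0\le s\le1$, vanishes at $s=0$. It is locally constant outside the finitely many points $s_0\in(0,1)$ for which $1/s_0$ is an eigenvalue of $B$. Fix such a point, and let $\mathcal N$ be the set of $n$ for which $1/s_0$ is a singular value of $G_n$. Since these singular values are simple, it suffices to prove that the jump of $\nu(sq)$ at $s_0$ equals
\[
\sigma=\sum_{n\in\mathcal N}(-1)^n.
\]

Fix $0<k_0\le1$. Since $\tau[sq](k)\ne0$ for all $s$ and all $k\ne0$, the variation of $\arg\tau[sq]$ over $|k|\ge k_0$ is continuous in $s$. The operator $M$ is self-adjoint and odd in $k$. Hence, by (\ref{glob}), the variation over $[-k_0,k_0]$ equals
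\[
-2\tr\arctan M(k_0,s)+\mbox{a continuous function of }s.
\]

By subsection \ref{sep}, near $s_0$ we have $h_n(s)=\rho_n/(s_0-s)+O(c^{n+1})$. Here $\rho_n>0$ for $n\in\mathcal N$, and $\rho_n=0$ otherwise. Therefore
\[
M(k_0,s)=\frac{M_0}{s_0-s}+M_1(s),\qquad \|M_1(s)\|_{\Sp_1}\le ck_0,
\]
with $c$ independent of $k_0$ and $s$. The operator $M_0$ has finite rank. Its signature is $\sigma$, by (\ref{M}) and the linear independence of the functions $\varsigma^n$. Thus
\[
\tr\arctan\frac{M_0}{s_0-s}\to\pm\frac\pi2\sigma\quad\mbox{as }s\to s_0\mp0.
\]
Adding $M_1$ changes $\tr\arctan$ by at most $\|M_1\|_{\Sp_1}$, because the derivative of $\tr\arctan X$ in the direction $M_1$ is $\tr[(I+X^2)^{-1}M_1]$. So the jump of $2\pi\nu(sq)$ is $2\pi\sigma+O(k_0)$. Letting $k_0\to0$ completes the proof. \qed

\section{Proofs of theorems \ref{gauss} and \ref{prof}}\label{s9}

\subsection{Proof of theorem \ref{gauss}}

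Here $G_n=G_n[f]$ and $\eta=n+1/2$. Note that $G_n[af]=aG_n$. By theorem \ref{radial}, $af\in\cR$ for all positive $a\notin\mathcal A$.

\emph{Item 1.} Write $G_n\varphi=\sqrt f\,\psi$ and $G_{n+1}\varphi=\sqrt f\,\tilde\psi$, where $\psi,\tilde\psi$ are the integrals in (\ref{Gn}) with the factor $2$. They are bounded, and $r\psi'+\eta\psi=r\tilde\psi'+(\eta+1)\tilde\psi$. Hence $u=\psi-\tilde\psi$ satisfies $\tilde\psi=ru'+\eta u$ and $\psi=ru'+(\eta+1)u$. Integration by parts gives
\[
\|G_n\varphi\|^2-\|G_{n+1}\varphi\|^2=\int_0^\infty(2\eta f-rf')|u|^2\,dr\ge0,
\]
with equality only if $G_{n+1}\varphi=0$. These operators have infinite rank, so the min-max principle gives $0<\beta_{j,n+1}<\beta_{j,n}$. Grouping the terms of (\ref{alt}) in pairs, we find
\[
\nu(af)=\#\{(j,n):\ n\mbox{ even},\ a_{j,n}<a<a_{j,n+1}\},\qquad a\notin\mathcal A.
\]
This proves item 1.

\emph{Item 2.} Let $F_0=2F(r_0)$. We first show that, for fixed $j$,
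\begin{equation}\label{harm}
F_0\,a_{j,n}=n+\tfrac12+(j-\tfrac12)\omega+o(1),\qquad n\to\infty.
\end{equation}
This is the usual harmonic approximation (cf.\ \cite{Si2}), and we give the argument for our operators.

Substitute $r=r_0e^{x/\sqrt\eta}$ and put $U(x)=F(r)/F(r_0)$. Then
\[
c\min(x^2,\eta)\le\eta(1-U)\le c'x^2,\qquad \eta(1-U)\to\omega^2x^2/2.
\]
The operator $\eta G_n/F_0$ is unitarily equivalent to $\sqrt U\Lambda\sqrt U$ on $L^2(\R)$, where $\Lambda=(1+\eta^{-1/2}\partial_x)^{-1}$. So the numbers $\lambda_j=\eta(1-(\eta\beta_{j,n}/F_0)^2)$ are the min-max values of the form
\[
\mathcal E_\eta(\varphi)=\int_\R\eta(1-U)\big(|\varphi|^2+|\Lambda\psi|^2\big)dx+\int_\R\frac{\xi^2|\hat\psi|^2}{1+\xi^2/\eta}\,d\xi,\qquad \psi=\sqrt U\varphi.
\]
Here the Fourier transform is unitary. The limit form $\mathcal E(\varphi)=\int_\R(|\varphi'|^2+\omega^2x^2|\varphi|^2)dx$ has the eigenvalues $(2j-1)\omega$.

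For $\varphi\in C_0^\infty$ we have $\mathcal E_\eta(\varphi)\to\mathcal E(\varphi)$. Hence $\limsup\lambda_j\le(2j-1)\omega$.

Conversely, let $\|\varphi_\eta\|_2$ and $\mathcal E_\eta(\varphi_\eta)$ be bounded as $\eta\to\infty$. Then $\|\psi_\eta-\varphi_\eta\|_2\to0$, and the $\psi_\eta$ are tight both in $x$ and in $\xi$. Along a subsequence, $\varphi_\eta$, $\psi_\eta$ and $\Lambda\psi_\eta$ therefore converge in $L^2$ to the same limit $\varphi$. Fatou's lemma gives $\mathcal E(\varphi)\le\liminf\mathcal E_\eta(\varphi_\eta)$. Applying this to the first $j$ eigenfunctions and their linear combinations, we get $\liminf\lambda_j\ge(2j-1)\omega$. This proves (\ref{harm}).

Since $\omega\notin\mathbb Z$, the multiples of $\omega$ in $\R/2\mathbb Z$ are dense or form a cyclic group of order at least three. So there is $J$ such that every closed arc of length $2/3$ contains one of $\omega,2\omega,\dots,J\omega$. Thus for each $a$ there are $j\le J$ and an even integer $n$ with
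\[
n+\tfrac16\le F_0a-\tfrac12-(j-\tfrac12)\omega\le n+\tfrac56.
\]
If $a$ is large, then $n$ is large, and (\ref{harm}) gives $a_{j,n}<a<a_{j,n+1}$. It remains to apply item 1.

\emph{Item 3.} Let $f=e^{-r^2}$, $\varphi=r^{1/2}e^{-5r^2/2}$ and $\chi=r^{3/2}e^{-3r^2/2}$. Then
\[
\langle G_0\varphi,\chi\rangle=\tfrac1{20},\qquad \|\varphi\|^2=\tfrac1{10},\qquad \|\chi\|^2=\tfrac1{18}.
\]
Hence $\beta_{1,0}\ge3/(2\sqrt5)>2/3$, that is, $a_{1,0}<1.5$.

For the other singular values we compare $f$ with $f_1=\lambda/(\lambda^2+r^2)$, $\lambda=2^{-1/2}$. Note that $2rf_1=\operatorname{sech}(y-\ln\lambda)$. By \cite{SY}, the system (\ref{zs}) with $q=f_1$ has a nonzero $L^2$ solution exactly when $1/\beta=\eta-\frac12+j$ for some integer $j\ge1$. The argument of subsection \ref{sep} applies to $f_1$ and gives $\beta_{j,n}[f_1]\le1/(n+j)$.

Now $f\le\sqrt{2/e}\,f_1$, and $G_n[f]=(f/f_1)^{1/2}G_n[f_1](f/f_1)^{1/2}$. Therefore
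\[
a_{j,n}\ge(n+j)\sqrt{e/2}\ge\sqrt{2e}>2.3\quad\mbox{for }(j,n)\ne(1,0).
\]
So for $1.5\le a\le2.3$ we have $a\notin\mathcal A$ and $\nu(af)=1$. \qed

\subsection{Proof of theorem \ref{prof}}

Let $b=\bS q_0$. By (\ref{mass}), applied to $\Theta_{t_*}b$, the function $D_{t_*}$ has a single zero $z_1$, and $D_{t_*}=c|z-z_1|^2+O(|z-z_1|^3)$ with $c>0$. By the implicit function theorem, for $t$ near $t_*$ the function $D_t$ has a unique critical point $z(t)$ near $z_1$. It is a minimum and depends smoothly on $t$.

Define $L(t)\geq0$ by $cL^2=D_t(z(t))$. The right side is smooth, is nonnegative on both sides of $t_*$, vanishes at $t_*$, and is positive for $t<t_*$. So $L/(t_*-t)$ has a finite limit $\kappa$. By Taylor's formula,
\[
D_t(z(t)+Lw)/(cL^2)\to1+|w|^2\quad\mbox{in }C^2_{loc}.
\]
Since $\bF\Theta_tb$ is bounded, (\ref{dens}) gives (\ref{lump}).

Near $z_1$ we have $D_t\ge c'(L^2+|z-z(t)|^2)$ and $|\nabla D_t|\le c''|z-z(t)|$. By (\ref{dens}), $|q|^2$ is bounded there by a constant times $(L^2+|z-z(t)|^2)^{-1}$. Away from $z_1$, the solution is bounded uniformly in $t<t_*$, by lemma \ref{basic}. Together with (\ref{lump}), this proves (\ref{rate}).Now let $q_0$ be even. Then $D_t$ is even, so $z(t)=0$. For an even symmetric potential, $K_0$ anticommutes with the reflection $z\mapsto-z$, and hence $\tau(0)$ is real. Put $H(t,b)=\tau[\Theta_tb](0)$. Then $cL^2=H^2$, so $\kappa>0$ if the zero of $H(\cdot,b)$ at $t_*$ is simple.

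Let $\mathcal U$ be the set of even data satisfying the assumptions of the theorem. It is open in the space of even symmetric Schwartz functions, and $\bS$ maps it homeomorphically onto itself. It suffices to show that all zeros of $H(\cdot,b)$ on $[0,\infty)$ are simple for $b$ in an open dense subset of $\mathcal U$. By lemma \ref{basic}, these zeros lie in a bounded interval, locally uniformly in $b$. So this property is open.

To prove density, let $H(t,b)=0$ and $p=\Theta_tb$. We denote the variable of $p$ again by $z$, and put $K=PpR$. Since $\|p\|_2^2<2\pi$, lemma \ref{det} and the identity $|\tau|^2=D$ show that $\dot\tau[p](0)\ne0$.

The differential of ${\det}_3$ vanishes at an operator whose kernel has dimension at least two. So the kernel of $I-iK$ is spanned by one function $u$, and the kernel of its transpose by one functional $l(h)=\int\vartheta h$. The differential of ${\det}_3(I-iK)$ is then a nonzero multiple of $\delta K\mapsto l(\delta K\,u)$. The equations
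\[
u=iP(pRu),\qquad \vartheta=-iR(pP\vartheta)
\]
show that $pRu$ and $\vartheta$ are Schwartz functions. By (\ref{Kdot}), $l(\dot Ku)=l(1)\ell_0(u)$, so this product is not zero. As $z\to\infty$,
\[
u=\frac{i\ell_0(u)}z+O(|z|^{-2}),\qquad P\vartheta=\frac{l(1)}{\pi z}+O(|z|^{-2}).
\]
Let $\chi\in C_0^\infty$, $\chi\not\equiv0$, be radial, nonnegative and supported far from the origin. Then
\[
l(P\chi Ru)=-\int\chi\,(P\vartheta)\,Ru=-\int\chi\Big(\frac{i\,l(1)\ell_0(u)}{\pi|z|^2}+O(|z|^{-3})\Big)\ne0.
\]
Hence the derivative of $H(t,\cdot)$ at $b$ in the even symmetric direction $\Theta_{-t}\chi$ is not zero.

The zeros of $H(\cdot,b)$ on $[0,\infty)$ form a compact set, so finitely many such directions $b_1,\dots,b_N$ serve for all of them. Thus $0$ is a regular value of the real function $(t,\varepsilon)\mapsto H(t,b+\sum\varepsilon_ib_i)$ for $t\ge0$ and small $\varepsilon\in\R^N$. By Sard's theorem, for almost every small $\varepsilon$ all its zeros in $t$ are simple. \qed

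\end{document}
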